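# Leray solutions as the hydrodynamic limit of abstract kinetic equations, with application to the Landau–Coulomb and nonlinear Fokker–Planck equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a large-data, global-in-time version of the conditional theorem of Bardos, Golse and Levermore for abstract collision operators. The hypotheses concern the collision operator alone. They require neither bilinearity nor a spectral gap, and nothing is assumed about compactness of the solutions. Along a subsequence, renormalized solutions on the three-dimensional torus with relative entropy $O(\varepsilon^2)$ converge strongly, up to acoustic oscillations, to a global weak solution of the incompressible Navier–Stokes–Fourier system. If the initial entropy converges to that of the limiting datum, the velocity is a Leray solution, even for ill-prepared data. The theorem applies to the Landau equation with Coulomb interaction and to the nonlinear Fokker–Planck equation, as well as to the BGK and hard-sphere Boltzmann equations.

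## 1. Introduction

### 1.1. Presentation of the problem

Consider the kinetic equation

$$\varepsilon^2\partial_tF+\varepsilon\, v\cdot\nabla_xF=\mathcal C[F],\qquad x\in\mathbb T^3,\quad v\in\mathbb R^3. \tag{1.1}$$

Bardos, Golse and Levermore [BGL91] showed that if $\mathcal C$ conserves mass, momentum and energy and satisfies an H-theorem, then fluctuations of size $\varepsilon$ around a Maxwellian obey the incompressible Navier–Stokes–Fourier system. Their theorem does not depend on the form of $\mathcal C$, but it assumes that the fluctuations and the nonlinear terms converge. This assumption has been removed in two settings.

For strong solutions near equilibrium, the approach of Bardos and Ukai [BU91] has been made abstract by Gervais and Lods [GL24] for bilinear operators, and by Gervais [G26] for non-bilinear ones. The latter work assumes a spectral gap and small data in $H^s_x$, $s>d/2$.

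For data that only have finite entropy, the goal is to reach Leray solutions globally in time. After [BGL93, LiM01], this was achieved for the BGK model by Saint-Raymond [SR03], for the cutoff Boltzmann equation by Golse and Saint-Raymond [GSR04, GSR09] and Levermore and Masmoudi [LM10], and without cutoff by Arsénio [A12]. Each proof is tied to its operator. To our knowledge, there is no abstract theorem in this setting. For the Landau equation [Gu06, R21, CRT22, CGT26] and for nonlinear Fokker–Planck equations [G26, CHH26], the derivations of the Navier–Stokes–Fourier system that we know concern strong solutions near equilibrium.

We prove such an abstract theorem and apply it to the Landau–Coulomb and nonlinear Fokker–Planck equations. We also obtain a description of the initial layers, analogous to that of [G26], for data that are merely in $L^2$.

### 1.2. Notations and abstract framework

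The torus $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$ carries its normalized measure. We set $M=(2\pi)^{-3/2}e^{-|v|^2/2}$, $\langle v\rangle=(1+|v|^2)^{1/2}$ and $\langle f,g\rangle=\int fgM\,dv$, extended bilinearly to complex functions. The norm of $L^p(M\,dv)$ is $\|\cdot\|_p$, and $\mathcal V=L^2(M\,dx\,dv)$.

Let $\Pi$ be the orthogonal projection onto $\mathcal K=\operatorname{Span}\{1,v_1,v_2,v_3,|v|^2\}$, and let $f^\perp=f-\Pi f$. The spaces

$$X=L^2(M^{5/4}dv),\qquad X'=L^2(M^{3/4}dv)$$

are dual for $\langle\cdot,\cdot\rangle$. Hölder's inequality gives $\|f\|_{3/2}\lesssim\|f\|_X\le\|f\|_2$. We fix a smooth $\chi$ with $\mathbf 1_{B_1}\le\chi\le\mathbf 1_{B_2}$ and put $\chi_R=\chi(\cdot/R)$.

To a density $F=F(v)\ge0$ we associate

$$G=F/M,\quad s=\sqrt G,\quad h=s-1,\quad N=\|h\|_2^2,\quad H=\int(G\log G-G+1)M\,dv.$$

One has $N\le H$. The entropy dissipation $D=D(F)\in[0,\infty]$ is formally $-\int\mathcal C[F]\log F\,dv$.

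For each $\lambda\in(1,2]$ we fix a *truncation of level $\lambda$*. This is a smooth concave function $\beta$ that equals the identity on $[0,\lambda]$ and is constant on $[\lambda^2,\infty)$. We write $\gamma=\beta'(G)$. When $H+D<\infty$, the collision operator is given through the linear forms

$$\mathcal C_\beta[F](\phi)=\int\mathcal C[F]\,\gamma\,\phi\,dv,\qquad\phi\in C_c^\infty(\mathbb R^3).$$

These forms and $D$ are assumed to be measurable in $F$. Finally, we set

$$S=H+\sqrt D+D,\qquad w=\big(2h-(\Pi h)^2\big)^\perp,\qquad E_\lambda=\int_{G\ge\lambda}\big(\langle v\rangle F+M^{4/5}\big)dv+\min(1,N^2).$$

The function $w$ is a second-order approximation of $(\log G)^\perp$. The quantity $E_\lambda$ measures the part of $F$ that is far from $M$.

The operator $L$ below is the opposite of the linearized collision operator.

**Structural Assumptions 1.** The linear operator $L:C_c^\infty\to X'$ satisfies the following.

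* **(L1)** It is symmetric, commutes with orthogonal changes of variables, and satisfies $\Pi L=0$. If $\operatorname{supp}\phi\subset B_R$, then $\|L\phi\|_{X'}\le C_R\|\phi\|_{C^2}$.
* **(L2)** $\mathcal E(\phi):=\langle L\phi,\phi\rangle\gtrsim\|\phi^\perp\|_X^2$.
* **(L3)** Let $\ell\in\{0,1\}$ and $f\in X$. If $\langle f,(\ell+L)\phi\rangle=0$ for all $\phi\in C_c^\infty$, then $f\in\mathcal K$.

**Structural Assumptions 2.** The following hold for every $F$ with $H+D<\infty$ and every level $\lambda$. The constants may depend on $\lambda$ but not on $F$.

* **(N1)** *Relaxation:* $\|h^\perp\|_X\lesssim\sqrt D+N$.
* **(N2)** *Control by the dissipation:* if $\operatorname{supp}\phi\subset B_R$, then
$$|\mathcal C_\beta[F](\phi)|\le\sqrt D\,\big(\mathcal E(\phi)^{1/2}+C_R\|\phi\|_{C^2}\sqrt S\big).$$
* **(N3)** *Linearization:* $|\mathcal C_\beta[F](\phi)+\langle w,L\phi\rangle|\le C_\phi(\sqrt D+N)\sqrt S$.
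* **(N4)** *Conservation:* for $\xi\in\mathcal K$ and $R\ge1$,
$$|\mathcal C_\beta[F](\xi\chi_R)|^2\le C_\xi\,D\,\big(R^8D+E_\lambda+e^{-R}\big).$$

By (N1), $\|w\|_X\lesssim\sqrt D+N$. Hence (N3) follows from (N1) and (N2) when $S$ is bounded below.

**Definition 1.1.** A measurable $F\ge0$ is a *renormalized solution* of (1.1) with datum $F_{\rm in}$ if, for almost every $t>0$,

$$\int H(F(t))\,dx+\frac1{\varepsilon^2}\int_0^t\!\!\int D(F)\le\int H(F_{\rm in})\,dx<\infty, \tag{1.2}$$

$$\iint\langle v\rangle^2F(t)\le\iint\langle v\rangle^2F_{\rm in}, \tag{1.3}$$

and if, for every level $\lambda$,

$$(\varepsilon^2\partial_t+\varepsilon v\cdot\nabla_x)\,M\beta(G)=\mathcal C_\beta[F]+m \tag{1.4}$$

holds weakly on $[0,\infty)\times\mathbb T^3\times\mathbb R^3$, with datum $M\beta(G_{\rm in})$, for some Radon measure $m\ge0$.

No local conservation law is required.

### 1.3. Statement of the main result

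We write $F^\varepsilon=M(1+\frac\varepsilon2f^\varepsilon)^2$, that is, $f^\varepsilon=2h^\varepsilon/\varepsilon$. Let $A=v\otimes v-\frac13|v|^2I$ and $B=\frac12(|v|^2-5)v$. Lemma 2.3 defines the semigroup $e^{-\tau L}$ and the positive constants

$$\nu=\langle A_{12},L^{-1}A_{12}\rangle,\qquad\kappa=\tfrac25\langle B_1,L^{-1}B_1\rangle.$$

**Theorem 1.2 (Abstract hydrodynamic limit).** *Suppose that Assumptions 1 and 2 hold. Let $F^\varepsilon$, $\varepsilon\to0$, be any sequence of renormalized solutions with $\int H(F^\varepsilon_{\rm in})\,dx=O(\varepsilon^2)$. Along a subsequence,*

$$f^\varepsilon_{\rm in}\rightharpoonup f_{\rm in}\ \text{ in }\mathcal V,\qquad\varepsilon^{-2}\int H(F^\varepsilon_{\rm in})\,dx\to\tfrac12\|f_{\rm in}\|_{\mathcal V}^2+\delta$$

*for some $\delta\ge0$, and the following hold.*

***(1) Hydrodynamic limit and initial layers.*** *One has $f^\varepsilon=f_{\rm NS}+f^\varepsilon_{\rm ac}+f^\varepsilon_{\rm kin}+f^\varepsilon_{\rm err}$, with the following terms.*

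* *The limit is $f_{\rm NS}=u\cdot v+\frac12\theta(|v|^2-5)$. The pair $(u,\theta)$ is bounded and weakly continuous in $L^2_x$, has gradient in $L^2_{t,x}$, and is a global weak solution of*
$$\partial_tu+\nabla\cdot(u\otimes u)+\nabla p=\nu\Delta u,\qquad\nabla\cdot u=0,\qquad\partial_t\theta+\nabla\cdot(u\theta)=\kappa\Delta\theta. \tag{1.5}$$
*Its data are $u(0)=\mathbb P\langle f_{\rm in},v\rangle$ and $\theta(0)=\frac15\langle f_{\rm in},|v|^2-5\rangle$, where $\mathbb P$ is the Leray projector.*
* *The acoustic part is*
$$f^\varepsilon_{\rm ac}=c_0|v|^2+\sum_{k\ne0}\ \sum_{\omega=\pm\sqrt{5/3}\,|k|}V_{(k,\omega)}(t,v)\,e^{i(k\cdot x-\omega t/\varepsilon)}.$$
*Here $c_0$ is a constant, and the amplitudes do not depend on $\varepsilon$ and solve (2.13).*
* *The kinetic layer is $f^\varepsilon_{\rm kin}(t)=e^{-tL/\varepsilon^2}f_{\rm in}^\perp$.*
* *The error $f^\varepsilon_{\rm err}$ tends to $0$ strongly in $L^2(0,t_*;\mathcal V)$ for every $t_*<\infty$.*

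***(2) Energy inequality.*** *For every $t\ge0$,*

$$\tfrac12\|u(t)\|_{L^2}^2+\nu\int_0^t\|\nabla u\|_{L^2}^2\le\tfrac12\|u(0)\|_{L^2}^2+\delta. \tag{1.6}$$

*In particular, $u$ is a Leray solution if $\delta=0$.*

***(3) Uniform convergence.*** *If $\delta=0$ and (1.6) is an equality on $[0,t_*]$, then $f^\varepsilon_{\rm err}\to0$ in $L^\infty(0,t_*;\mathcal V)$.*

**Remark 1.3.** Every $f_{\rm in}\in\mathcal V$ arises with $\delta=0$: take $F^\varepsilon_{\rm in}=M(1+\varepsilon f_{\rm in}\mathbf 1_{|f_{\rm in}|\le\varepsilon^{-1/2}})$. By weak–strong uniqueness, part (3) then applies as long as a strong Navier–Stokes solution exists. We obtain no rate of convergence.

**Remark 1.4.** The energy inequality of [GSR09] has the whole initial entropy on its right-hand side. In (1.6) the thermal, acoustic and microscopic parts of that entropy have been removed.

The theorem applies to the following models. Here $\rho$, $U$ and $T$ are the density, bulk velocity and temperature of $F$.

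**Theorem 1.5.** *Assumptions 1 and 2 hold for:*

1. *the Landau operator with Coulomb interaction,*
$$\mathcal C[F]=\nabla_v\cdot\int a(v-v_*)(F_*\nabla F-F\nabla F_*)\,dv_*,\qquad a(y)=\frac1{|y|}\Big(I-\frac{y\otimes y}{|y|^2}\Big);$$
2. *the nonlinear Fokker–Planck operator $\mathcal C[F]=\nabla_v\cdot(T\nabla_vF+(v-U)F)$;*
3. *the BGK operator and the hard-sphere Boltzmann operator.*

We prove no existence result, and the proofs use none. For the Landau equation, the large-data theory is that of renormalized solutions with defect measure, due to Villani [V96]; see also [AV04]. The construction in [V96] is written in the whole space, and we use the periodic version of this notion. Section 3.4 shows that it is contained in Definition 1.1. For the other models, see [CHY25], [P89] and [DL89, DL91, BGL93].

### 1.4. Idea of the proof

The main point is that $N/\varepsilon^2$ cannot concentrate in $(t,x)$. The truncated fluctuation $(\beta(G)-1)/\varepsilon$ is $O(1/\varepsilon)$ in $L^\infty$. It solves a transport equation whose source is, up to velocity derivatives, the sum of a term bounded in $L^2$ and a measure of mass $O(\varepsilon)$. The two powers of $\varepsilon$ cancel in a duality argument, so velocity averages are bounded in $L^2_tH^{1/30}_x$.

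A pointwise inequality, which uses two truncation levels, then transfers this information from the averages to $N$. No coercivity is needed where the gas is far from equilibrium. This matters for the Landau and Fokker–Planck operators, whose diffusion coefficients may vanish or be unbounded there.

Several ingredients come from earlier work.

* The square root, the form of (N1) and the truncated conservation laws follow [GSR09].
* The control of the defect measure by global conservation follows [A12].
* Velocity averaging goes back to [GLPS88]. Other ways of obtaining nonlinear compactness from the transport operator appear in [GSR04, ASR19].
* The filtering of acoustic waves and the structure of their resonances come from [Sc94, LiM01, M01, Da02, JL11].

### 1.5. Outline of the paper

Section 2 proves Theorem 1.2. Sections 3, 4 and 5 prove the three parts of Theorem 1.5. The averaging lemma is proved in the appendix.

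## 2. The abstract hydrodynamic limit theorem

### 2.1. Estimates in the velocity variable

Put $z=\beta(G)-1$ and $Z=\min(1,\sqrt D+N)$. Since $|z-2h|\lesssim\min(|h|,h^2)$, we have

$$|z|\le3,\qquad|z|\lesssim|h|,\qquad\|z-2h\|_{3/2}\lesssim\min(N^{1/2},N^{2/3}). \tag{2.1}$$

**Lemma 2.1.** *Every $F$ satisfies $\int_{G\ge\lambda}\langle v\rangle^2F\lesssim H+N^{3/4}$. Under (N1) alone, for every $\eta>0$,*

$$E_\lambda\le\eta H+C_\eta Z^{9/8}. \tag{2.2}$$

*In particular $E_\lambda\lesssim S$.*

*Proof.* Let $\mu=\int_{G\ge\lambda}M\le1$. Chebyshev's inequality gives $\mu\lesssim N$. It also gives $\mu\lesssim\|h^\perp\|_{3/2}^{3/2}+\|\Pi h\|_4^4$, so that $\mu\lesssim Z^{3/2}$ under (N1). By Hölder's inequality, $\int_{G\ge\lambda}M^{4/5}\lesssim\mu^{3/4}$.

Let $K\ge e^2$. Where $G\le KM^{-1/10}$, we have $\langle v\rangle^2F\lesssim KM^{4/5}$. Elsewhere,

$$\big(\log K+|v|^2/20\big)F\le F\log G\le2(G\log G-G+1)M.$$

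Taking $K=e^2$ proves the first claim. For (2.2), take $K$ so large that $2\langle v\rangle\le\eta(\log K+|v|^2/20)$ for all $v$. ∎

**Lemma 2.2.** *Let $z$ correspond to the level $2$. For every $\eta>0$ there is a level $\lambda$, with corresponding function $\tilde z$, such that*

$$N\le\eta H+C_\eta\big(\|\Pi z\|_2^2+\langle\tilde z,1\rangle^2+D^{3/4}\big).$$

*Proof.* We may assume $N>\eta H$. For $K=K(\eta)$ large, $\int_{G\ge K}h^2M\le2H/\log K\le N/2$. Therefore

$$N\le C_\eta\int\min(h^2,1)M\,dv. \tag{2.3}$$

Now $\min(h^2,1)\le2|\Pi h|^2+2|h^\perp|^{3/2}$. By (2.1) and (N1),

$$N\le C_\eta\big(\|\Pi z\|_2^2+D^{3/4}+N^{4/3}+N^{3/2}\big).$$

This proves the claim when $N$ is below some threshold $N_\eta>0$.

Suppose $N\ge N_\eta$. Since $\min(h^2,1)\le|z|$, (2.3) gives both $N\le C_\eta$ and $\|z\|_1\ge c_\eta>0$. The functions $z$ and $\tilde z$ have the same negative part, and $\tilde z\le\lambda^2-1$. Thus

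$$c_\eta\le\|z\|_1=\langle z,1\rangle+2\|\tilde z_-\|_1\le\langle z,1\rangle-2\langle\tilde z,1\rangle+2(\lambda^2-1).$$

Choose $\lambda$ with $4(\lambda^2-1)\le c_\eta$. Then $\|\Pi z\|_2^2+\langle\tilde z,1\rangle^2$ is bounded below while $N$ is bounded above, and the claim follows. ∎

**Lemma 2.3.** *Let $P\in X'$ satisfy $\Pi P=0$. There are $\phi_n\in C_c^\infty$ with $L\phi_n\to P$ in $X'$. The sequence $\phi_n^\perp$ has a limit $L^{-1}P$ in $X$, which depends only on $P$. The form $\langle P',L^{-1}P\rangle$ is symmetric, positive definite and invariant under orthogonal changes of variables.*

*Moreover, $L$ is essentially self-adjoint in $L^2(M\,dv)$, and the kernel of its closure is $\mathcal K$.*

*Proof.* The $\phi_n$ exist by the Hahn–Banach theorem and (L3) with $\ell=0$. By (L2), $\|\phi^\perp\|_X\lesssim\|L\phi\|_{X'}$, which gives the limit and its uniqueness. Symmetry and invariance follow from (L1).

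We have $\langle P,L^{-1}P\rangle=\lim\mathcal E(\phi_n)$. If this limit is zero, the Cauchy–Schwarz inequality gives $\langle P,\phi\rangle=\lim\langle L\phi_n,\phi\rangle=0$ for all $\phi$, so $P=0$.

By (L3) with $\ell=1$, the range of $1+L$ is dense in $L^2(M\,dv)$. A nonnegative symmetric operator with this property is essentially self-adjoint. The kernel is identified by $\Pi L=0$ and (L3). ∎

We record two consequences of Assumptions 2. Distinguishing $S\le1$ from $S\ge1$, we get

$$|\mathcal C_\beta[F](\phi)+\langle w,L\phi\rangle|\le C_\phi\big(\sqrt{DS}+N\min(1,S)^{1/2}\big). \tag{2.4}$$

By (N2), for every $\varsigma>0$,

$$2\varsigma^{-1}|\mathcal C_\beta[F](\phi)|-\mathcal E(\phi)\le\varsigma^{-2}D+C_\phi\,\varsigma^{-1}\sqrt{DS}. \tag{2.5}$$

### 2.2. Nonlinear compactness

All the preceding quantities are now evaluated at $F^\varepsilon(t,x,\cdot)$. Times are taken outside a null set, so that (1.2), (1.3) and the form of (1.4) integrated over $[0,t]$ hold. Fix such a time $t_*$ and let $Q=(0,t_*)\times\mathbb T^3$. By (1.2) and Hölder's inequality,

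$$\sup_t\int H\,dx\lesssim\varepsilon^2,\qquad\int_QD^q\lesssim\varepsilon^{4q}\quad(0<q\le1),\qquad\int_QS\lesssim\varepsilon^2. \tag{2.6}$$

The function $g^\varepsilon=z/\varepsilon$ is bounded in $L^\infty_t\mathcal V$ and satisfies $|g^\varepsilon|\le3/\varepsilon$. By (2.1), $g^\varepsilon-f^\varepsilon\to0$ in $L^\infty_tL^{3/2}(M\,dx\,dv)$. It solves

$$(\varepsilon\partial_t+v\cdot\nabla_x)\,Mg^\varepsilon=\varepsilon^{-2}\big(\mathcal C_\beta[F^\varepsilon]+m^\varepsilon\big). \tag{2.7}$$

**Lemma 2.4.** *Let $R_\varepsilon=3\log(1/\varepsilon)$. For every level $\lambda$ and every $\xi\in\mathcal K$,*

$$\int_Q|\mathcal C_\beta[F^\varepsilon](\xi\chi_{R_\varepsilon})|+\int_{t\le t_*}\langle v\rangle^2\chi_{R_\varepsilon}\,dm^\varepsilon\ \lesssim\ \varepsilon^{7/2}+\varepsilon^2\Big(\int_QE_\lambda\Big)^{1/2}\ \lesssim\ \varepsilon^3. \tag{2.8}$$

*Proof.* The first integral is estimated by (N4), (2.6) and the Cauchy–Schwarz inequality.

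For the second, test (1.4) with $\langle v\rangle^2\chi_{R_\varepsilon}$ on $[0,t_*]$. The collision term has just been estimated. By $\beta(G)\le G$, (1.3) and Lemma 2.1, the boundary terms contribute at most

$$\varepsilon^2\iint\langle v\rangle^2\big(F^\varepsilon_{\rm in}-\chi_{R_\varepsilon}M\beta(G^\varepsilon_{\rm in})\big)\le\varepsilon^2\iint_{G^\varepsilon_{\rm in}\ge\lambda}\langle v\rangle^2F^\varepsilon_{\rm in}+4\varepsilon^2\int_{|v|\ge R_\varepsilon}\langle v\rangle^2M\lesssim\varepsilon^{7/2}.$$

The last inequality in (2.8) follows from $E_\lambda\lesssim S$. ∎

**Proposition 2.5.** *The sequence $\varepsilon^{-2}N$ is equi-integrable on $Q$. For every $\phi\in L^2(M\,dv)$, the part of $\langle g^\varepsilon,\phi\rangle$ with spatial frequencies $|k|\ge n$ tends to $0$ in $L^2(Q)$ as $n\to\infty$, uniformly in $\varepsilon$.*

*Proof.* Let $\Phi(t,x,v)$ be a test function supported in a fixed velocity ball. We use (2.7), (N2), (2.8) and the bound $\int_Q\sqrt{DS}\lesssim\varepsilon^3$. For small $\varepsilon$ they give

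$$\Big|\int_Q\big\langle g^\varepsilon,(\varepsilon\partial_t+v\cdot\nabla_x)\Phi\big\rangle\Big|\lesssim\|\Phi\|_{L^2_{t,x}C^2_v}+\varepsilon\|\Phi\|_{L^\infty_{t,x}C^2_v}.$$

The last term also accounts for the boundary terms at $t=0$ and $t=t_*$.

Apply Lemma A.1 to $\mathbf 1_{(0,t_*)}Mg^\varepsilon$. For $\phi\in C_c^\infty$, the average $\langle g^\varepsilon,\phi\rangle$ is then bounded in $L^2_tH^{1/30}_x\cap L^\infty_tL^2_x$, hence in $L^r(Q)$ for some $r>2$.

Since $g^\varepsilon$ is bounded in $L^\infty_t\mathcal V$, we may approximate any $\phi\in L^2(M\,dv)$ by test functions. This proves the second claim. It also shows that $\langle g^\varepsilon,\phi\rangle^2$ is equi-integrable, at every level.

Now divide the inequality of Lemma 2.2 by $\varepsilon^2$. The first term on the right is $O(\eta)$ in $L^1(Q)$, the next two are equi-integrable, and the last is $O(C_\eta\varepsilon)$ in $L^1(Q)$. As $\eta$ is arbitrary, the first claim follows. ∎

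From now on the level is $2$, and $W^\varepsilon=\Pi g^\varepsilon$.

**Corollary 2.6.** *The left-hand side of (2.8) is $o(\varepsilon^3)$, and $f^\varepsilon-W^\varepsilon\to0$ in $L^2(0,t_*;\mathcal V)$. For $\phi\in C_c^\infty$ and every polynomial $P\perp\mathcal K$, we have in $L^1(Q)$*

$$\varepsilon^{-2}\big(\mathcal C_\beta[F^\varepsilon](\phi)+\langle w,L\phi\rangle\big)\to0, \tag{2.9}$$

$$\varepsilon^{-1}\langle g^\varepsilon,P\rangle-\big\langle\varepsilon^{-2}w+\tfrac12(W^\varepsilon)^2,P\big\rangle\to0. \tag{2.10}$$

*Proof.* The sequence $\varepsilon^{-2}(\sqrt D+N)$ is equi-integrable, and $S\to0$ in measure. Hence, for every $q>0$,

$$\int_Q(\sqrt D+N)\min(1,S)^q=o(\varepsilon^2). \tag{2.11}$$

With (2.2), this gives $\int_QE_2=o(\varepsilon^2)$ and the first claim. With (2.4), it gives (2.9).

Splitting $\|h^\perp\|_2^2=\langle h,h^\perp\rangle$ according to whether $G<2$, we find

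$$\|h^\perp\|_2^2\le\min(1,N)^{1/3}\|h^\perp\|_{3/2}+E_2^{1/2}\|h^\perp\|_2.$$

Thus $\int_Q\|h^\perp\|_2^2=o(\varepsilon^2)$. By (2.1) and (2.11), we also have $\int_Q\|\Pi(z-2h)\|_2^2=o(\varepsilon^2)$. This proves the second claim.

Finally, $z-2h=\Theta(h)$ with $\Theta(y)=\beta((1+y)^2)-1-2y$. This function is Lipschitz on $\mathbb R$ and equals $y^2$ near $0$. Comparing $\Theta(h)$ with $\Theta(\Pi h)$ gives

$$|z-2h-(\Pi h)^2|\lesssim\min(1,|h|+|\Pi h|)\,\big(|h^\perp|+|\Pi h|^2\big).$$

Hölder's inequality with exponents $6,\frac32,6$ then yields

$$|\langle z-w-2(\Pi h)^2,P\rangle|\lesssim\min(1,N)^{1/6}(\sqrt D+N).$$

Now (2.10) follows from (2.11) and the second claim. ∎

### 2.3. Proof of Theorem 1.2

#### 2.3.1. Filtering

For $k\in\mathbb Z^3$, the symmetric operator $\xi\mapsto\Pi(v\cdot k\,\xi)$ on $\mathcal K$ has eigenvalues $\omega\in\{0,\pm\sqrt{5/3}\,|k|\}$. We call the mode $\alpha=(k,\omega)$ *slow* if $\omega=0$, and *acoustic* otherwise. Let $\mathcal K_\alpha$ be its eigenspace, and set

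$$\Omega_\alpha=v\cdot k-\omega,\qquad e_\alpha^\varepsilon=e^{i(k\cdot x-\omega t/\varepsilon)}.$$

Then $\Omega_\alpha\mathcal K_\alpha\perp\mathcal K$. For $k\neq0$ the eigenspaces are as follows.

* The slow one consists of the functions $\xi=u\cdot v+\frac12\theta(|v|^2-5)$ with $k\cdot u=0$. For these, $\Omega_\alpha\xi=A:k\otimes u+\theta\,B\cdot k$.
* Each acoustic one is spanned by $|v|^2+5k\cdot v/\omega$.

Write $W^\varepsilon=\sum_\alpha V^\varepsilon_\alpha(t)e^\varepsilon_\alpha$, with $V^\varepsilon_\alpha$ in the complexification of $\mathcal K_\alpha$. For $\xi\in\mathcal K_\alpha$, test (2.7) with $\varepsilon^{-1}\xi\chi_{R_\varepsilon}\overline{e^\varepsilon_\alpha}$. Since $|g^\varepsilon|\le3/\varepsilon$, removing $\chi_{R_\varepsilon}$ from the left-hand side costs less than any power of $\varepsilon$. By Corollary 2.6, uniformly in $t\le t_*$,

$$\langle V^\varepsilon_\alpha(t)-V^\varepsilon_\alpha(0),\xi\rangle+i\int_0^t\!\!\int\big\langle\varepsilon^{-2}w+\tfrac12(W^\varepsilon)^2,\Omega_\alpha\xi\big\rangle\,\overline{e^\varepsilon_\alpha}=o(1).$$

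The integrand is equi-integrable. By the Arzelà–Ascoli theorem and a diagonal extraction, $V^\varepsilon_\alpha\to V_\alpha$ in $L^\infty(0,t_*)$ for all $\alpha$ and $t_*$. Each $V_\alpha$ is absolutely continuous, $V_{-\alpha}=\overline{V_\alpha}$, and $\sum_\alpha V_\alpha(0)e^{ik\cdot x}=\Pi f_{\rm in}$. The sum $\sum_\alpha\|V_\alpha(t)\|_2^2$ is bounded in $t$.

Proposition 2.5 and Corollary 2.6 now give

$$f^\varepsilon-\sum_\alpha V_\alpha e^\varepsilon_\alpha\to0\quad\text{in }L^2(0,t_*;\mathcal V).$$

The sum defines $f_{\rm NS}+f^\varepsilon_{\rm ac}$. Its slow part is $f_{\rm NS}+c_0|v|^2$, where $c_0$ is constant because $\Omega_{(0,0)}=0$. By Lemma 2.3 and the spectral theorem, $e^{-\tau L}f_{\rm in}^\perp\to0$ as $\tau\to\infty$. Therefore $f^\varepsilon_{\rm kin}$ and $f^\varepsilon_{\rm err}$ tend to $0$ in $L^2(0,t_*;\mathcal V)$.

#### 2.3.2. The averaged system and its dissipation

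Let $\phi\in C_c^\infty$. Testing (2.7) with $\phi\,\overline{e^\varepsilon_\alpha}$ and using the Riemann–Lebesgue lemma, we obtain

$$\varepsilon^{-2}\int\mathcal C_\beta[F^\varepsilon](\phi)\,\overline{e^\varepsilon_\alpha}\,dx\to i\langle\Omega_\alpha V_\alpha,\phi\rangle\quad\text{in }\mathcal D'(0,t_*). \tag{2.12}$$

The sequence $\varepsilon^{-2}w$ is bounded in $L^1(Q;X)$. By (2.9), (2.12) and Lemma 2.3, for every polynomial $P\perp\mathcal K$,

$$\varepsilon^{-2}\int\langle w,P\rangle\,\overline{e^\varepsilon_\alpha}\,dx\to-i\langle\Omega_\alpha V_\alpha,L^{-1}P\rangle\quad\text{in }\mathcal D'(0,t_*).$$

In the quadratic term we may replace $W^\varepsilon$ by $\sum V_\alpha e^\varepsilon_\alpha$. The resulting series converges absolutely in $L^1_t$, and only its resonant terms survive in the limit. Thus, for $\xi\in\mathcal K_\alpha$,

$$\frac d{dt}\langle V_\alpha,\xi\rangle+\langle\Omega_\alpha V_\alpha,L^{-1}(\Omega_\alpha\xi)\rangle+\frac i2\sum_{\alpha_1+\alpha_2=\alpha}\langle V_{\alpha_1}V_{\alpha_2},\Omega_\alpha\xi\rangle=0. \tag{2.13}$$

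Put $d_\alpha=\langle\Omega_\alpha V_\alpha,L^{-1}(\Omega_\alpha\overline{V_\alpha})\rangle$. By Lemma 2.3 and homogeneity in $k$, we have $d_\alpha\approx|k|^2\|V_\alpha\|_2^2$. We claim that, for $0<t_1<t_2$,

$$\liminf\varepsilon^{-4}\int_{t_1}^{t_2}\!\!\int D\ge\int_{t_1}^{t_2}\sum_\alpha d_\alpha. \tag{2.14}$$

Apply (2.5) with $\varsigma=\varepsilon^2$ to a finite real sum $\sum_\alpha\Phi_\alpha(t,v)\overline{e^\varepsilon_\alpha}$, where each $\Phi_\alpha$ is a finite sum of products of test functions in $t$ and in $v$. By (2.12), the left-hand side of (2.14) is at least

$$\sum_\alpha\int_{t_1}^{t_2}\Big(2i\langle\Omega_\alpha V_\alpha,\Phi_\alpha\rangle-\langle L\Phi_\alpha,\overline{\Phi_\alpha}\rangle\Big)dt.$$

By Lemma 2.3 we may let $L\Phi_\alpha\to-i\Omega_\alpha\overline{V_\alpha}$ in $L^2(t_1,t_2;X')$. This gives (2.14). In particular, $\sum|k|^2\|V_\alpha\|_2^2\in L^1(0,\infty)$.

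#### 2.3.3. The slow modes

For $\xi_j=\rho_j+u_j\cdot v+\frac12\theta_j(|v|^2-3)$, Gaussian integration gives

$$\langle\xi_1\xi_2,A\rangle=u_1\otimes u_2+u_2\otimes u_1-\tfrac23(u_1\cdot u_2)I,\qquad\langle\xi_1\xi_2,B\rangle=\tfrac52(\theta_1u_2+\theta_2u_1). \tag{2.15}$$

Suppose that $\alpha_1,\alpha_2$ are acoustic and that $\alpha=\alpha_1+\alpha_2$ is slow, with $k\ne0$. Then $\omega_2=-\omega_1$ and $|k_1|=|k_2|$, so $k\cdot k_1=k\cdot k_2$. Take $\xi_j=|v|^2+5k_j\cdot v/\omega_j$ and $\xi=u\cdot v+\frac12\theta(|v|^2-5)\in\mathcal K_\alpha$. Then

$$\langle\xi_1\xi_2,\Omega_\alpha\xi\rangle=-\frac{25}{\omega_1^2}(k\cdot k_1)(k\cdot u)+\frac{25\,\theta}{\omega_1}\,k\cdot(k_1-k_2)=0. \tag{2.16}$$

The left-hand side also vanishes when $k=0$, since then $\Omega_\alpha=0$.

The slow modes therefore satisfy a closed system. By (2.15), its quadratic fluxes are $u\otimes u-\frac13|u|^2I$ and $\frac52(\theta+2c_0)u$.

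To compute the linear term, rotate $k$ onto the first axis. The functions $A_{12}$, $A_{13}$ and $B_1$ are orthogonal for the form of Lemma 2.3, by parity, and $\|\frac12(|v|^2-5)\|_2^2=\frac52$. Hence the slow part of (2.13) is exactly (1.5), and

$$\sum_{\rm slow}\|V_\alpha\|_2^2=\|u\|_{L^2}^2+\tfrac52\|\theta\|_{L^2}^2+15c_0^2,\qquad\sum_{\rm slow}d_\alpha=\nu\|\nabla u\|_{L^2}^2+\tfrac52\kappa\|\nabla\theta\|_{L^2}^2.$$

This proves part (1).

#### 2.3.4. Energy identities for the temperature and the acoustic waves

Mollify the equation for $\theta$ in $x$, and multiply it by the mollified temperature truncated at heights $\pm K$. Since $u\cdot\nabla\theta\in L^1(Q)$, we can remove the mollification. The transport term then vanishes, because $\nabla\cdot u=0$. Letting $K\to\infty$ gives the energy equality for $\theta$ at every time.

Next, use (2.13) with $\xi=\overline{V_\alpha}$ and sum over the acoustic modes with $|k|\le n$. Up to a constant factor, the cubic term is the sum of $I_3$ over the triples with $\alpha_1+\alpha_2+\alpha_3=0$, $\alpha_3$ acoustic and $|k_3|\le n$. Here

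$$I_j=\langle V_{\alpha_1}V_{\alpha_2}V_{\alpha_3},\Omega_{\alpha_j}\rangle,\qquad I_1+I_2+I_3=0.$$

If $\alpha_1$ is slow, then $\alpha_2$ is acoustic, $|k_2|=|k_3|$, and $I_1=0$ by (2.16). These terms cancel under the exchange of $\alpha_2$ and $\alpha_3$. The case where $\alpha_2$ is slow is the same.

If all three modes are acoustic, there is equality in a triangle inequality for $k_1,k_2,k_3$. These vectors therefore lie on one line through the origin. On each such line, the acoustic modes satisfy $\sum\|V_\alpha\|_2\lesssim(\sum|k|^2\|V_\alpha\|_2^2)^{1/2}$. Young's convolution inequality on each line gives

$$\sum_{\text{acoustic triples}}|I_3|\lesssim\Big(\sum_\alpha\|V_\alpha\|_2^2\Big)^{1/2}\sum_\alpha|k|^2\|V_\alpha\|_2^2\ \in L^1_t.$$

We may thus let $n\to\infty$, and the full sum vanishes by symmetry. So the acoustic part also satisfies its energy equality. Consequently,

$$\begin{aligned}\mathfrak d(t)&:=\tfrac12\sum_\alpha\big(\|V_\alpha(0)\|_2^2-\|V_\alpha(t)\|_2^2\big)-\int_0^t\sum_\alpha d_\alpha\\&=\tfrac12\|u(0)\|^2_{L^2}-\tfrac12\|u(t)\|^2_{L^2}-\nu\int_0^t\|\nabla u\|^2_{L^2}.\end{aligned} \tag{2.17}$$

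#### 2.3.5. The kinetic layer

Put $t=\varepsilon^2\tau$ with $0<\tau<\tau_0$. For the measure $d\tau\,dx$, the integrals of $H$ and $D$ are $O(\varepsilon^2)$, and that of $S$ is $O(\varepsilon)$. By (2.4),

$$\varepsilon^{-1}\mathcal C_\beta[F^\varepsilon](\phi)+\langle f^\varepsilon,L\phi\rangle\to0\quad\text{in }L^1(d\tau\,dx).$$

Test (2.7) with $\varepsilon^{-1}\Phi$, where $\Phi$ is a product of test functions in $x$ and in $v$. The term $v\cdot\nabla_x$ contributes $O(\varepsilon)$. The defect measure contributes $o(1)$ by Corollary 2.6. Therefore, uniformly in $\tau$,

$$\big(f^\varepsilon(\varepsilon^2\tau)-f_{\rm in},\Phi\big)_{\mathcal V}+\int_0^\tau\big(f^\varepsilon(\varepsilon^2\tau'),L\Phi\big)_{\mathcal V}\,d\tau'=o(1).$$

By essential self-adjointness, the only bounded weak solution of the limiting equation is $\hat f(\tau)=e^{-\tau L}f_{\rm in}$. Hence $f^\varepsilon(\varepsilon^2\tau)\rightharpoonup\hat f(\tau)$ weakly in $\mathcal V$, uniformly in $\tau\le\tau_0$.

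Now apply (2.5) with $\varsigma=\varepsilon$ to finite sums $\Phi(\tau,x,v)$ of products of test functions. Since $C_c^\infty$ is a core for $L$,

$$\liminf\varepsilon^{-4}\int_0^{\varepsilon^2\tau_0}\!\!\!\int D\ge\sup_\Phi\int_0^{\tau_0}(2\hat f-\Phi,L\Phi)_{\mathcal V}\,d\tau=\tfrac12\big(\|f_{\rm in}\|_{\mathcal V}^2-\|\hat f(\tau_0)\|_{\mathcal V}^2\big). \tag{2.18}$$

The right-hand side tends to $\frac12\|f_{\rm in}^\perp\|^2_{\mathcal V}$ as $\tau_0\to\infty$.

#### 2.3.6. Proof of the energy inequality and of uniform convergence

There is a continuous function $\varpi$, with values in $[\frac12,1]$ and $\varpi(0)=1$, such that $G\log G-G+1\ge2\varpi(h)h^2$.

Let $t_\varepsilon$ be a sequence of times, and let $Y^\varepsilon$ be relatively compact in $\mathcal V$. Since $h^\varepsilon(t_\varepsilon)\to0$ in measure, $(1-\varpi(h^\varepsilon))Y^\varepsilon\to0$ in $\mathcal V$. Expanding $\frac12\iint\varpi(h^\varepsilon)|f^\varepsilon-Y^\varepsilon|^2M$, we obtain

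$$\tfrac14\|f^\varepsilon(t_\varepsilon)-Y^\varepsilon\|_{\mathcal V}^2\le\varepsilon^{-2}\int H(F^\varepsilon(t_\varepsilon))\,dx-(f^\varepsilon(t_\varepsilon),Y^\varepsilon)_{\mathcal V}+\tfrac12\|Y^\varepsilon\|_{\mathcal V}^2+o(1). \tag{2.19}$$

Applied to the data with $Y^\varepsilon=f_{\rm in}$, this gives $\delta\ge0$.

Suppose that $t_\varepsilon\to t$ and $t_\varepsilon/\varepsilon^2\to\infty$. Take $Y^\varepsilon=\sum_\alpha V_\alpha(t)e^\varepsilon_\alpha(t_\varepsilon,\cdot)$. Then $(f^\varepsilon(t_\varepsilon),Y^\varepsilon)_{\mathcal V}\to\sum\|V_\alpha(t)\|_2^2$. We bound the entropy by (1.2), and we use (2.14) and (2.18) on disjoint time intervals. This gives

$$\limsup\tfrac14\|f^\varepsilon(t_\varepsilon)-Y^\varepsilon\|_{\mathcal V}^2\le\delta+\mathfrak d(t). \tag{2.20}$$

The right-hand side is therefore nonnegative. By (2.17), this is (1.6).

Under the hypotheses of part (3), $\delta=0$ and $\mathfrak d=0$ on $[0,t_*]$. Then $\sum\|V_\alpha\|_2^2$ is continuous, so $(V_\alpha)_\alpha$ is continuous in time with values in $\ell^2$. It suffices to show that $f^\varepsilon_{\rm err}(t_\varepsilon)\to0$ whenever $t_\varepsilon\to t$ in $[0,t_*]$ and $t_\varepsilon/\varepsilon^2\to\tau\in[0,\infty]$.

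If $\tau=\infty$, this follows from (2.20). If $\tau<\infty$, then $(f_{\rm NS}+f^\varepsilon_{\rm ac}+f^\varepsilon_{\rm kin})(t_\varepsilon)\to\hat f(\tau)$ in $\mathcal V$. Moreover, $f^\varepsilon(t_\varepsilon)\to\hat f(\tau)$ in $\mathcal V$ by (1.2), (2.18) and (2.19) with $Y^\varepsilon=\hat f(\tau)$. This completes the proof. ∎

## 3. Application to the Landau–Coulomb equation

### 3.1. Functional framework

Let $b=\nabla\cdot a=-2y/|y|^3$, so that $\nabla\cdot b=-8\pi\delta_0$. For functions of $(v,v_*)$, put

$$\widetilde\nabla=a^{1/2}(v-v_*)\,(\nabla_v-\nabla_{v_*}).$$

Let $(\cdot,\cdot)_*$ and $\|\cdot\|_*$ be the inner product and norm of $L^2(\frac12MM_*\,dv\,dv_*)$. Set $J=2\widetilde\nabla(ss_*)$, in the sense of distributions on $\{v\ne v_*\}$. With $\psi=\gamma\phi$,

$$D=\|J\|_*^2,\qquad\mathcal E(\phi)=\|\widetilde\nabla(\phi+\phi_*)\|_*^2,\qquad\mathcal C_\beta[F](\phi)=-\big(J,\,ss_*\widetilde\nabla(\psi+\psi_*)\big)_*. \tag{3.1}$$

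If $D<\infty$, then $s\in H^1_{\rm loc}$; compare [De15]. Indeed, suppose $F\neq0$ and fix $v_0$. Choose a test function $\zeta\ge0$, supported away from $v_0$, with $\int\zeta s>0$. Integrating $a^{1/2}J$ against $\zeta(v_*)$ shows that $(a*(\zeta s))\nabla s\in L^2$ near $v_0$. The matrix $a*(\zeta s)$ is smooth and positive definite there.

It follows that $F\in L^1\cap L^3_{\rm loc}$, that $\bar a=a*F\in L^\infty_{\rm loc}$, and that $\bar b=b*F\in L^2_{\rm loc}$. So (3.1) is well defined, and

$$\mathcal C_\beta[F](\phi)=-\int(\bar a\nabla F-\bar bF)\cdot\nabla\psi\,dv.$$

### 3.2. The linear assumptions and the relaxation estimate

The matrix $\mathsf a=a*M$ is smooth and satisfies $\langle v\rangle^{-3}I\lesssim\mathsf a\lesssim I$ [Gu02]. We have

$$L\phi=-M^{-1}\nabla\cdot\big(M(\mathsf a\nabla\phi-\mathsf K\phi)\big),\qquad\mathsf Kf=b*(Mf)+a*(vMf).$$

For test functions, $\mathsf K\phi=a*(M\nabla\phi)$. Hence $|L\phi|\lesssim\langle v\rangle\|\phi\|_{C^2}$, and (L1) follows from (3.1).

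**Assumptions (L2) and (N1).** Write $v-v_*=r\sigma$ with $\sigma\in\mathbb S^2$. Let $\mathsf P$ be the average in $\sigma$ at fixed $r$ and $v+v_*$. The weight $MM_*$ does not depend on $\sigma$, so $\mathsf P$ is an orthogonal projection in $X\otimes X$.

We have $\widetilde\nabla=2r^{-3/2}\nabla_\sigma$ and $r^{-3}\gtrsim(MM_*)^{1/4}$. The Poincaré inequality on the sphere therefore gives

$$\|(1-\mathsf P)\Psi\|_{X\otimes X}\lesssim\|\widetilde\nabla\Psi\|_*.$$

The Boltzmann operator with constant kernel, linearized at the Gaussian $M^{5/4}$, has a spectral gap [Gr63, BM05]. Since $\Pi$ is bounded on $X$, this means that

$$\|f^\perp\|_X\lesssim\|(1-\mathsf P)(f+f_*)\|_{X\otimes X}\qquad(f\in X).$$

Taking $f=\phi$ gives (L2). For (N1), take $f=h$ and use $h+h_*=ss_*-1-hh_*$, together with $\|hh_*\|_{X\otimes X}\le N$.

**Assumption (L3).** Since $a,b\in L^1+L^\infty$, the operator $\mathsf K$ is bounded from $X$ to $L^2+L^\infty$. A function $f$ as in (L3) solves

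$$\ell Mf-\nabla\cdot(M\mathsf a\nabla f)=-\nabla\cdot(M\mathsf Kf).$$

By elliptic regularity, $f\in H^1_{\rm loc}$.

Put $\mathcal A(g)=\int M\mathsf a\nabla g\cdot\nabla g$. Since $\mathsf av=-b*M$, we have $\nabla\cdot(\mathsf av)=8\pi M$. For compactly supported $g\in H^1$, expanding $\int M|\mathsf a^{1/2}(\nabla g-\frac12vg)|^2\ge0$ gives

$$\int Mg^2\,\mathsf av\cdot v\le4\mathcal A(g)+16\pi\int M^2g^2. \tag{3.2}$$

Let $\zeta=\chi_{R_n}\min(1,nM^{1/8})$, where $R_n\ge n$ is so large that $n\|f\mathbf 1_{|v|\ge R_n}\|_X\le1$. Testing the equation with $\zeta^2f$ yields

$$\ell\|\zeta f\|_2^2+\mathcal A(\zeta f)=\int Mf^2\,\mathsf a\nabla\zeta\cdot\nabla\zeta+\int M\,\mathsf Kf\cdot\big(\zeta\nabla(\zeta f)+\zeta f\nabla\zeta\big).$$

We have $|\nabla\zeta|\lesssim\langle v\rangle$ and

$$\mathsf a\nabla\zeta\cdot\nabla\zeta\le\tfrac1{32}\zeta^2\,\mathsf av\cdot v+Cn^2M^{1/4}\mathbf 1_{|v|\ge R_n}.$$

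By (3.2) and the lower bound on $\mathsf a$, the right-hand side of the identity is at most $\frac18\mathcal A(\zeta f)+C_f(1+\mathcal A(\zeta f)^{1/2})$.

Thus $\zeta f$ is bounded for the Hilbert norm $(\|\cdot\|_X^2+\mathcal A+\ell\|\cdot\|_2^2)^{1/2}$, and it converges to $f$ in $X$. By Mazur's lemma and mollification, some sequence $\phi_n\in C_c^\infty$ converges to $f$ in this Hilbert norm.

Since $\mathcal E\le2\mathcal A$, the identities $\langle f,(\ell+L)\phi_n\rangle=0$ imply $\mathcal E(\phi_n)\to0$. Then (L2) gives $f^\perp=0$.

### 3.3. Nonlinear estimates

The following lemma controls the derivative of the truncation. It uses no upper or lower bound on $\bar a$.

**Lemma 3.1.** *If $\phi\in C_c^\infty$ and $|\phi|+|\nabla\phi|\le\langle v\rangle^2$, then*

$$\mathcal I:=\|ss_*\,\phi\,a^{1/2}\nabla\gamma\|_*^2\lesssim\|\phi\|_\infty^2D+E_\lambda.$$

*Proof.* By Section 3.1, $\mathcal I$ is finite. Let $\Gamma(r)=\int_0^ry^2\beta''(y)^2dy$. This function is bounded and vanishes on $[0,\lambda]$.

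We have $ss_*J=a^{1/2}(G_*\nabla G-G\nabla G_*)$. Since $a(y)y=0$, we also have $\int aM_*\nabla G_*\,dv_*=\bar b+\bar av$, where the integral is the limit of its truncations by $\chi_R(v_*)$. Therefore

$$\mathcal I=\big(J,\ ss_*\,\phi^2G\beta''(G)\,a^{1/2}\nabla\gamma\big)_*+\frac12\int M\phi^2\,\nabla\Gamma(G)\cdot(\bar b+\bar av)\,dv.$$

The first term is at most $C\|\phi\|_\infty\sqrt{D\mathcal I}$. In the second we integrate by parts and use $\nabla\cdot\bar b=-8\pi F$. It is then at most

$$C\int_{G\ge\lambda}M^{4/5}\big(F+(|a|+|b|)*F\big)dv.$$

In the convolution, use $F\le2M+F\mathbf 1_{G\ge\lambda}$. Since $(|a|+|b|)*M^{4/5}$ is bounded, the integral is $O(E_\lambda)$. Young's inequality concludes the proof. ∎

**Assumption (N2).** We have $|ss_*\gamma-1|\le s\gamma|h_*|+|s\gamma-1|\lesssim|h|+|h_*|$. Since $|a|*M$ is bounded,

$$\|(ss_*\gamma-1)a^{1/2}\nabla\phi\|_*^2\lesssim\|\nabla\phi\|_\infty^2N.$$

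Together with Lemmas 3.1 and 2.1, this gives

$$\big|\mathcal C_\beta[F](\phi)+\big(J,\widetilde\nabla(\phi+\phi_*)\big)_*\big|\lesssim\|\phi\|_{C^1}\sqrt{DS}. \tag{3.3}$$

The Cauchy–Schwarz inequality now gives (N2).

**Assumption (N3).** Integration by parts on each sphere gives

$$\big(\widetilde\nabla\Psi,\widetilde\nabla(\phi+\phi_*)\big)_*=(\Psi,\Lambda)_*,\qquad\Lambda=-4r^{-3}\Delta_\sigma(\phi+\phi_*).$$

Since $\phi+\phi_*$ is even in $v-v_*$, we have $|\Lambda|\lesssim\|\phi\|_{C^2}/r$. In particular, $\Lambda\in X'\otimes X'$. The form $\Psi\mapsto(\Psi,\Lambda)_*$ vanishes on functions independent of $\sigma$, and it equals $\langle f,L\phi\rangle$ for $\Psi=f+f_*$.

Let $\xi=\Pi h$. Then

$$2ss_*=2+(\xi+\xi_*)^2+(2h-\xi^2)+(2h-\xi^2)_*+2(hh_*-\xi\xi_*).$$

The first two terms do not depend on $\sigma$. The next two contribute $\langle w,L\phi\rangle$. The last has norm $O(\sqrt N\|h^\perp\|_X)$ in $X\otimes X$. Thus (N3) follows from (3.3) and (N1).

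**Assumption (N4).** Put $\vartheta=\gamma\chi_R$, so that $\psi=\vartheta\xi$ and

$$\nabla\psi=\vartheta\nabla\xi+\xi\gamma\nabla\chi_R+\xi\chi_R\nabla\gamma.$$

We estimate the three corresponding contributions to $\|ss_*\widetilde\nabla(\psi+\psi_*)\|_*^2$.

The third is $O(R^4D+E_\lambda)$ by Lemma 3.1. Since $F\gamma^2\le4M$, the second is at most $Ce^{-R}\int F\lesssim e^{-R}+E_\lambda$.

For the first, note that $a^{1/2}\nabla\xi=a^{1/2}(\nabla\xi)_*$. The contribution is therefore $\|ss_*(\vartheta-\vartheta_*)a^{1/2}\nabla\xi\|_*^2$. By symmetry we may restrict to the set $\vartheta>\vartheta_*$, on which $G\le4$ and $\vartheta_*<1$. We obtain the bound

$$C\iint\frac{\langle v\rangle^2M}{|v-v_*|}\,F_*\mathbf 1_{\vartheta_*<1}\,dv\,dv_*\lesssim\int_{\vartheta<1}F\lesssim E_\lambda+e^{-R}.$$

By (3.1), this proves (N4). ∎

### 3.4. Comparison with Villani's solutions

Consider a renormalized solution with defect measure in the sense of [V96, AV04], satisfying the energy and entropy dissipation inequalities. It conserves mass, so (1.2) and (1.3) hold. It also satisfies

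$$(\varepsilon^2\partial_t+\varepsilon v\cdot\nabla_x)\beta_0(F)\ge\beta_0'(F)\,\mathcal C[F] \tag{3.4}$$

for smooth concave $\beta_0$ with $\beta_0(0)=0$ and $0\le\beta_0'(r)\lesssim(1+r)^{-1}$. If strict concavity is required, add $\eta r/(1+r)$ and let $\eta\to0$.

Since $\sqrt F\in H^1_{\rm loc}(dv)$ for almost every $(t,x)$, the right-hand side of (3.4) is the form $\phi\mapsto-\int(\bar a\nabla F-\bar bF)\cdot\nabla(\beta_0'(F)\phi)$. The datum is attained strongly in $L^1$, by weak continuity, (1.2) and strict convexity of the entropy.

It remains to pass from functions of $F$ to functions of $F/M$. Choose $\beta_0$ equal to the identity on $[0,\lambda]$ and constant on $[\lambda^{3/2},\infty)$. Let $\pi$ be a smooth probability density supported in $(1,\lambda^{1/2})$. Take $\beta(r)=\int y\beta_0(r/y)\pi(y)\,dy$ as the truncation of level $\lambda$. Then

$$M\beta(G)=\int_0^\infty y\,\beta_0(F/y)\,\frac{\pi(y/M)}M\,dy,\qquad\beta'(G)=\int_0^\infty\beta_0'(F/y)\,\frac{\pi(y/M)}M\,dy.$$

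Given a test function $\Phi\ge0$, apply (3.4) to $y\beta_0(\cdot/y)$ with the test function $\Phi\,\pi(y/M)/M$. Then integrate in $y$, which ranges over a compact subset of $(0,\infty)$. This gives (1.4).

## 4. Application to the nonlinear Fokker–Planck equation

### 4.1. Functional framework and linear assumptions

For $F=0$ we set $D=0$ and $\mathcal C_\beta=0$, and there is nothing to prove. Otherwise put

$$p=\frac{v-U}T-v,\qquad J=2\nabla h+ps.$$

Then $p=\nabla\xi_F$ for some $\xi_F\in\mathcal K$, and $T\nabla F+(v-U)F=TMsJ$. Consequently, for any $\xi\in\mathcal K$,

$$D=T\|J\|_2^2,\qquad\mathcal C_\beta[F](\phi)=-T\langle J,s\nabla(\gamma\phi-\xi)\rangle,\qquad s\nabla\gamma=G\beta''(G)(J-ps). \tag{4.1}$$

The freedom in $\xi$ expresses the conservation laws.

Here $L\phi=(-\Delta+v\cdot\nabla)\phi^\perp$ and $\mathcal E(\phi)=\|\nabla\phi^\perp\|_2^2$. Assumption (L1) is immediate, and (L2) follows from the Gaussian Poincaré inequality. In (L3), a cutoff argument allows polynomial test functions. The operator $\ell+L$ is a bijection on the polynomials orthogonal to $\mathcal K$, and polynomials are dense in $X'$. Hence $f^\perp=0$.

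Call $F$ *close* if $N+D\le\eta_0$, where $\eta_0$ is a small constant, and *far* otherwise.

### 4.2. Densities far from equilibrium

If $F$ is far, then $\sqrt N\lesssim\sqrt D+N$, which gives (N1). Also $1+N\lesssim D+E_\lambda$ and $S\gtrsim1$. By Lemma 2.1, assumptions (N2)–(N4) then follow from the estimate

$$|\mathcal C_\beta[F](\phi)|^2\lesssim D\,(R^8D+1+N), \tag{4.2}$$

for $\phi$ supported in $\{|v|\le2R\}$ with $|\phi|+|\nabla\phi|\le\langle v\rangle^2$.

To prove (4.2), let $y=|v-U|^2/T$. Then $T(1+|p|^2)\lesssim y+T\langle v\rangle^2$. By (4.1) with $\xi=0$, it is enough to show that

$$\int_{|v|\le2R}\langle v\rangle^6(T+y)\min(F,M)\,dv\lesssim R^8D+1+N. \tag{4.3}$$

Let $\mathcal M$ be the Maxwellian of unit mass with velocity $U$ and temperature $T$. Write $\sqrt F=\mu\sqrt{\mathcal M}+r$, with $r\perp\sqrt{\mathcal M}$ in $L^2(dv)$. Then $\mu^2\le\rho\le2+2N$, and

$$D=4T\int\mathcal M\,\big|\nabla(r/\sqrt{\mathcal M})\big|^2dv=\int\big(4T|\nabla r|^2+(y-6)r^2\big)dv.$$

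The Poincaré inequality gives $\int r^2\le D/4$, so $\int(T|\nabla r|^2+yr^2)\lesssim D$. By Hardy's inequality, $\int_{|v|\le2R}(T+y)r^2\lesssim R^2D$.

Now $\min(F,M)\le2r^2+2\min(\rho\mathcal M,M)$. The first term contributes $O(R^8D)$ to (4.3). For the second, we use

$$T\min(\rho\mathcal M,M)\le\rho^{2/3}M^{1/3},\qquad y\min(\rho\mathcal M,M)\le\rho^{1/2}\,y\,\mathcal M^{1/2}M^{1/2}.$$

Since $\int y^2\mathcal M=15$, this term contributes $O(1+\rho)$. This proves (4.3).

### 4.3. Densities close to equilibrium

If $F$ is close, then $\|G-1\|_1$ is small. Hence $\rho\le2$ and $3\rho T\ge\int\min(|v-U|^2,1)F\gtrsim1$. It follows that $\|J\|_2\lesssim\sqrt D$.

Take the inner product of $p=J-2\nabla h-ph$ with $p$, and integrate by parts. Since $p$ is affine, we get $\|p\|_2\lesssim\sqrt D+\sqrt N+\|p\|_2\sqrt N$. For small $\eta_0$ this gives

$$\|p\|_2+|T-1|\lesssim\sqrt{N+D},\qquad|p|\le\tfrac14\langle v\rangle. \tag{4.4}$$

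**Assumption (N1).** We have $\nabla(2h+\xi_F)=J-ph$, and the right-hand side is $O(\sqrt D+N)$ in $X$. The Poincaré inequality for $M^{5/4}$ gives

$$\|h^\perp\|_X+\|p+2\nabla\Pi h\|_2\lesssim\sqrt D+N. \tag{4.5}$$

**Assumptions (N2) and (N3).** The Gaussian inequality $\||v|h\|_2^2\le4\|\nabla h\|_2^2+6\|h\|_2^2$ and (4.4) give $\|\langle v\rangle h\|_2^2\lesssim N+D$. By (4.1), whenever $|\phi|\le\langle v\rangle^2$,

$$\|\phi\,s\nabla\gamma\|_2^2\lesssim\|\phi\|_\infty^2D+E_\lambda. \tag{4.6}$$

Consequently,

$$s\nabla(\gamma\phi-\Pi\phi)-\nabla\phi^\perp=(s\gamma-1)\nabla\phi-h\nabla\Pi\phi+\phi\,s\nabla\gamma$$

is $O(\|\phi\|_{C^1}\sqrt S)$ in $L^2(M\,dv)$. Thus

$$\mathcal C_\beta[F](\phi)=-T\langle J,\nabla\phi^\perp\rangle+O\big(\|\phi\|_{C^1}\sqrt{DS}\big).$$

With (4.4), this gives (N2). Next,

$$J=\nabla\big(2h-(\Pi h)^2+\xi_F\big)+p\,h^\perp+(p+2\nabla\Pi h)\,\Pi h.$$

Paired with $\nabla\phi^\perp$, the first term gives $\langle w,L\phi\rangle$. By (4.4) and (4.5), the other two give $O((\sqrt D+N)\sqrt S)$. This proves (N3).

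**Assumption (N4).** Since $sJ=\nabla G+pG$, (4.4) gives

$$\langle sJ,v\mathbf 1_{G>\lambda}\rangle=\int(G-\lambda)_+(|v|^2-3)M+\int_{G>\lambda}F\,p\cdot v\ \ge\ \frac12\int_{G>\lambda}|v|^2F-CE_\lambda.$$

By the Cauchy–Schwarz inequality, $\int_{G>\lambda}\langle v\rangle^2F\lesssim D+E_\lambda$.

Let $\phi=\xi\chi_R$. The function $\gamma\nabla\phi-\nabla\xi$ is $O(\langle v\rangle)$, and it vanishes unless $G>\lambda$ or $|v|\ge R$. With (4.6), we obtain

$$\|s\nabla(\gamma\phi-\xi)\|_2^2\lesssim R^4D+E_\lambda+e^{-R}.$$

By (4.1), this proves (N4). ∎

## 5. The BGK and Boltzmann equations

### 5.1. The BGK equation

Write the Maxwellian with the same moments as $F$ as $M\Gamma$, with $\Gamma=e^{\xi_F}$ and $\xi_F\in\mathcal K$. Put $J=2(s-\sqrt\Gamma)$. Then $\mathcal C[F]=M(\Gamma-G)$ and

$$D=\langle G-\Gamma,\log(G/\Gamma)\rangle\ge\|J\|_2^2,\qquad G-\Gamma=Js-\tfrac14J^2=J\sqrt\Gamma+\tfrac14J^2.$$

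Here $L\phi=\phi^\perp$, and Assumptions 1 are immediate. The first expression for $G-\Gamma$ gives (4.2), which settles the case where $F$ is far.

If $F$ is close, then $\|\sqrt\Gamma-1\|_2\le\sqrt N+\sqrt D$ is small. The parameters of $M\Gamma$ are therefore near those of $M$. More precisely, $\|\xi_F\|_2\lesssim\sqrt{N+D}$ and $\Gamma\lesssim M^{-1/10}$. A Taylor expansion gives, in $L^2(M\,dv)$,

$$2h=\xi_F+\tfrac14\xi_F^2+J+O(\|\xi_F\|_2^3).$$

This proves (N1). It also shows that $\|w-J^\perp\|_2\lesssim(\sqrt D+N)\sqrt S$.

Where $G\ge\Gamma M^{-1/10}$, we have $\langle v\rangle^2J^2\lesssim(G-\Gamma)\log(G/\Gamma)$. Elsewhere, $|J|\lesssim M^{-1/10}$. Splitting at $|v|=R$ gives

$$\|\langle v\rangle J\|_2^2\lesssim R^2D+e^{-R}\sqrt D\qquad(R\ge1). \tag{5.1}$$

Choosing $R=D^{-1/8}$ shows that the left-hand side is also $O(D^{3/4})=O(\sqrt{DS})$.

By conservation, for any $\xi\in\mathcal K$,

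$$\mathcal C_\beta[F](\phi)=-\langle J,\sqrt\Gamma(\gamma\phi-\xi)\rangle-\tfrac14\langle J^2,\gamma\phi-\xi\rangle.$$

The last term is controlled by (5.1). For $\xi=\Pi\phi$, we have $\|\sqrt\Gamma(\gamma\phi-\xi)-\phi^\perp\|_2\lesssim\|\phi\|_\infty\sqrt{N+D}$, which gives (N2) and (N3). For $\phi=\xi\chi_R$, we have $\|\sqrt\Gamma(\gamma\phi-\xi)\|_2^2\lesssim E_\lambda+e^{-R}$, which gives (N4). ∎

### 5.2. The hard-sphere Boltzmann equation

With the usual notation for collisions, set

$$d\mu=\tfrac14|v-v_*|MM_*\,d\sigma\,dv\,dv_*,\qquad[\phi]=\phi'+\phi_*'-\phi-\phi_*,$$

and let $J=2(s's_*'-ss_*)$ and $\mathsf m=\min(ss_*,s's_*')$. Then

$$\mathcal E(\phi)=\int[\phi]^2d\mu,\qquad\int J^2d\mu\le D,\qquad\mathcal C_\beta[F](\phi)=-\int J\big(\mathsf m+\tfrac14|J|\big)[\gamma\phi]\,d\mu.$$

The term containing $J|J|$ is $O(\|\phi\|_\infty D)$, which is allowed in (N2)–(N4).

**Linear assumptions.** Assumptions (L1) and (L2) are classical [Gr63]. Recall that $L=\nu_0(v)-\mathsf K$, with $\nu_0\approx\langle v\rangle$. With $r=|v-v_*|$, the kernel of $M^{1/2}\mathsf KM^{-1/2}$ is bounded by

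$$C(r+r^{-1})\exp\Big(-\frac{r^2}8-\frac{(|v|^2-|v_*|^2)^2}{8r^2}\Big).$$

Conjugation by $M^{-1/8}$ preserves this bound, with $\frac18$ replaced by $\frac3{32}$. Hence $\mathsf K$ is compact on $X'$, and $\ell+L:\nu_0^{-1}X'\to X'$ is Fredholm of index zero. Its range is $X'\cap\mathcal K^\perp$ for $\ell=0$, and $X'$ for $\ell=1$. Test functions are dense in its domain, so (L3) holds.

**Assumption (N1).** This is proved in [GSR09, Lemma 3.1]. It follows from the identity $h+h_*=ss_*-1-hh_*$ and the spectral gap for the bounded kernel $r/(1+r)$.

**Assumptions (N2) and (N3).** On $\{G<2\}$ we have $h^2\le2|\Pi h|^2+2|h^\perp|$. Therefore $\int\langle v\rangle h^2M\lesssim S$. Since $|\mathsf m\gamma-1|\lesssim|J|+|h|+|h_*|$, we get

$$\mathcal C_\beta[F](\phi)=-\int J[\phi]\,d\mu+O\big(\|\phi\|_\infty\sqrt{DS}\big).$$

This gives (N2). The form $\Psi\mapsto\int(\Psi'-\Psi)[\phi]\,d\mu$ is continuous on $X\otimes X$. It vanishes on functions of $\xi+\xi_*$, and it equals $\langle f,L\phi\rangle$ for $\Psi=f+f_*$. So (N3) follows from the decomposition of $2ss_*$ in Section 3.3.

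**Assumption (N4).** Let $\vartheta=\gamma\chi_R$. The function $[\vartheta\xi]$ vanishes outside the set $\mathcal B$ where one of $\vartheta,\vartheta_*,\vartheta',\vartheta_*'$ is less than $1$. By the collision symmetries and the bound $\mathsf m^2\vartheta^2\le4G_*$,

$$\int\mathsf m^2[\vartheta\xi]^2d\mu\lesssim\int_{\mathcal B}\xi^2G_*\,d\mu\lesssim\int_{\vartheta<1}\big(\langle v\rangle F+\langle v\rangle^5M\big)dv\lesssim E_\lambda+e^{-R}.$$

In the second step we separated the case $\vartheta_*<1$ from the case $\vartheta_*=1$, in which $G_*\le4$. This proves (N4) and completes the proof of Theorem 1.5. ∎

## Appendix A. An averaging lemma

**Lemma A.1.** *Let $g$ be defined on $\mathbb R\times\mathbb T^3\times\mathbb R^3$, with $\|g\|_{L^2}\le1$ and $\|g\|_{L^\infty}\le1/\varepsilon$. Suppose that*

$$\Big|\int g\,(\varepsilon\partial_t+v\cdot\nabla_x)\Phi\Big|\le\|\Phi\|_{L^2_{t,x}C^2_v}+\varepsilon\|\Phi\|_{L^\infty_{t,x}C^2_v}$$

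*for all $\Phi\in C_c^\infty(\mathbb R\times\mathbb T^3\times B_R)$. Then, for $\phi\in C_c^\infty(B_R)$, the average $\varrho=\int g\phi\,dv$ satisfies $\|\varrho\|_{L^2_tH^{1/30}_x}\le C_{\phi,R}$, uniformly in $\varepsilon$.*

*Proof.* Let $y\in C_c^\infty(\mathbb R\times\mathbb T^3)$ have spatial frequencies $|k|\approx2^j$, with $\|y\|_{L^2}\lesssim1$ and $\|y\|_{L^\infty}\lesssim1/\varepsilon$. Put $K=2^{j/6}$, $l=2^{-j}K$ and $y_r=y(t-\varepsilon r,x-rv)$. Integration by parts in $r$ gives

$$y\phi=\Phi_0+(\varepsilon\partial_t+v\cdot\nabla_x)\Phi_1,\qquad\Phi_0=\frac\phi l\int_0^ly_r\,dr,\qquad\Phi_1=\phi\int_0^l\Big(1-\frac rl\Big)y_r\,dr.$$

By Plancherel's theorem in $(t,x)$,

$$\|\Phi_0\|_{L^2}^2\lesssim\sup_{\tau,\ |k|\approx2^j}\int_{B_R}\min\big(1,\,l^{-2}|\varepsilon\tau+v\cdot k|^{-2}\big)dv\lesssim K^{-1}.$$

By Bernstein's inequality, each velocity derivative of $y_r$ costs a factor $O(K)$. Since $H^4_v\subset C^2_v$,

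$$\|\Phi_1\|_{L^2_{t,x}C^2_v}+\varepsilon\|\Phi_1\|_{L^\infty_{t,x}C^2_v}\lesssim lK^4.$$

Hence $|\int\varrho y|\lesssim K^{-1/2}+2^{-j}K^5\lesssim2^{-j/12}$.

Let $\Delta_j$ be the smooth dyadic blocks in $x$. After truncation and mollification in time, we may take $y=\Delta_j^2\varrho$. This gives $\|\Delta_j\varrho\|_{L^2}\lesssim2^{-j/24}$, which proves the lemma. ∎
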